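\documentclass[oneside, 12pt]{amsart}

\usepackage{amssymb, amsmath, mathrsfs, booktabs}
\usepackage[colorlinks, linktocpage, citecolor = blue, linkcolor = blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\shI}{\mathscr{I}}
\newcommand{\shK}{\mathscr{K}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shM}{\mathscr{M}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\shQ}{\mathscr{Q}}
\newcommand{\shR}{\mathscr{R}}
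\newcommand{\shS}{\mathscr{S}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\quadand}{\quad\text{and}\quad}

\begin{document}

\title[Fano fourfolds of degree 23]
      {Witt vector liftings and prime Fano fourfolds of degree 23}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From the Frobenius pullback of the tautological sheaf on a Grassmannian we
construct smooth Fano fourfolds of Picard number one in characteristic two that
do not lift to the truncated Witt vectors $W_2$. We determine their miniversal
deformation completely: its base is the regular hypersurface
$a_1b_1+\ldots+a_5b_5=2$. Nearby fourfolds do lift to the Witt vectors, although
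their embedding into the Grassmannian never does. This produces complex Fano
fourfolds of Picard number one, index one and degree $23$, which appear to form a
new family. We also obtain obstructed Calabi--Yau threefolds of Picard number one,
and Fano fourfolds whose Hodge--de Rham spectral sequence does not degenerate.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, with Witt ring
$W$ and truncation $W_2=W/p^2W$. Since the work of Deligne and Illusie
\cite{Deligne; Illusie 1987}, liftability to $W_2$ has been the basic test for
whether a smooth proper $k$-scheme $X$ behaves like a complex manifold. The finer
invariant behind this test is the complete local $W$-algebra $A$ over which the
miniversal deformation of $X$ is defined. Over the complex numbers, two large
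classes of varieties have unobstructed deformations, namely Fano varieties and
varieties with $c_1=0$. One would like to know what becomes of the ring $A$ for
these two classes in positive characteristic.

For $c_1=0$, something remarkable happens already for surfaces. Ekedahl, Hyland and
Shepherd-Barron \cite{Ekedahl; Hyland; Shepherd-Barron 2012} found that for a
supersingular Enriques surface the ring $A$ is given by one equation of the form
$FG=2$. Schr\"oer \cite{Schroeer 2021} proved that for exceptional Enriques surfaces,
too, the ring $A$ is regular and $W$-flat, yet has no point with values in $W_2$.

For Fano varieties nothing of this sort occurs up to dimension three. Kawakami and
Tanaka \cite{Kawakami; Tanaka 2025} showed that every smooth Fano threefold lifts to
$W$ and satisfies Akizuki--Nakano Vanishing, so its deformations are unobstructed.
In higher dimensions there are smooth Fano varieties that violate Kodaira Vanishing.
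They were found in dimension six by Haboush and Lauritzen
\cite{Haboush; Lauritzen 1993}, and in dimension five by Totaro \cite{Totaro 2019},
who also observed that some of his examples cannot lift to characteristic zero.
Very recently, Waldron and Witaszek \cite{Waldron; Witaszek 2026} constructed a Fano
fourfold in characteristic two with $H^1(X,\O_X)\neq 0$.

The purpose of this paper is to exhibit the Enriques phenomenon on Fano fourfolds
of the most ordinary appearance: the Picard number is one, the anticanonical sheaf
is very ample, and the structure sheaf has no higher cohomology. For these
fourfolds we compute the ring $A$ exactly, and the answer has consequences over
the complex numbers.

The construction is short. Let $p=2$, let $G\subset\PP^9$ be the Grassmannian of
two-dimensional quotients of a five-dimensional vector space $V$, and let $\shE$ be
the tautological quotient. We consider zero schemes of global sections $s$ of
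$$
\shF=F^*(\shE)\otimes\O_G(1),
$$
where $F$ is the Frobenius map. Call $s$ \emph{special} if it has the form
$x_1^2\ell_1+\ldots+x_5^2\ell_5$, with $x_i\in V$ and linear forms $\ell_i$ in the
Pl\"ucker coordinates. The special sections form a subspace of codimension five,
and its general member has a smooth zero scheme. Our main result reads:

\begin{maintheorem}
(See \ref{fano invariants} and \ref{miniversal}.)
Suppose the zero scheme $X$ of $s$ is smooth of dimension four. Then $X$ is a Fano
variety of Picard number one. If $s$ is not special, $X$ is unobstructed and lifts
to $W$. If $s$ is special, $X$ does not lift to $W_2$, and the base of its
miniversal deformation is given by
$$
A=W[[a_1,\ldots,a_5,b_1,\ldots,b_5,t_1,\ldots,t_r]]/(a_1b_1+\ldots+a_5b_5-2),
$$
where $r=25+h^0(\Theta_X)$.
\end{maintheorem}

So liftability to $W_2$, unobstructedness and Akizuki--Nakano Vanishing all fail
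for Fano varieties of Picard number one, in the smallest dimension where they can.

Each of our fourfolds lifts to $W[\sqrt{2}]$. On the other hand, neither the sheaf
$\shF$ nor the embedding $X\subset G$ lifts to any Artin ring in which $2\neq 0$.
The generic fibers of the liftings are therefore not visible on the Grassmannian:

\begin{maintheorem}
(See \ref{complex fano}.)
There are smooth complex Fano fourfolds with very ample anticanonical class, whose
Picard group is generated by this class, with invariants
$$
K^4=23,\quad h^0(-K)=10,\quad h^{1,2}=0,\quad h^{1,3}=5,\quad h^{2,2}=52,
\quad h^1(\Theta)=34.
$$
\end{maintheorem}

Fano fourfolds of Picard number one and index one are not classified, and examples
are scarce. K\"uchle \cite{Kuechle 1995} and Frassineti \cite{Frassineti 2026}
searched among zero schemes in homogeneous bundles, and the latter counts $35$ known
families altogether. I am not aware of an earlier appearance of the family above.
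Constructing complex varieties by lifting from a small characteristic has
precedents, for example \cite{Bothmer; Erdenberger; Ludwig 2005}. The unusual
feature here is that the construction itself does not lift.

Passing to hyperplane sections brings us back to the case $c_1=0$:

\begin{maintheorem}
(See \ref{calabi-yau}.)
In characteristic two there are Calabi--Yau threefolds of Picard number one that
have obstructed deformations, do not lift to $W_2$, and lift to $W[\sqrt{2}]$.
\end{maintheorem}

Non-liftable Calabi--Yau threefolds go back to Hirokado \cite{Hirokado 1999}, and an
obstructed one in characteristic five is due to Cynk and van Straten
\cite{Cynk; van Straten 2009}. Those are resolutions of singular varieties and have
higher Picard number. Finally, for $\dim(V)=4$ the special sections define
supersingular Enriques surfaces, and we get:

\begin{maintheorem}
(See \ref{blowing-up}.)
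In characteristic two there are smooth Fano fourfolds whose Hodge--de Rham spectral
sequence does not degenerate on the $E_1$-page.
\end{maintheorem}

The proofs rest on a bilinear pairing. The obstruction to lifting $X$ inside $G$ is
a non-zero vector in a one-dimensional space. A five-dimensional space of
deformations that would move $X$ off the Grassmannian maps to this line, and the map
depends linearly on $s$. We show that it vanishes precisely for special $s$, and
that it accounts for the quadratic term $\sum a_ib_i$. No computer calculations are
involved.

\medskip
The material is arranged in the following way.
Section \ref{Frobenius pullbacks} collects the cohomology computations on
Grassmannians, and Section \ref{Zero schemes} introduces the fourfolds.
The pairing is analyzed in Section \ref{Pairing}, and leads to the ring $A$ in
Section \ref{Miniversal}. Section \ref{Complex} treats the complex fourfolds.
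Sections \ref{Threefolds} and \ref{Enriques} deal with Calabi--Yau threefolds and
Enriques surfaces.

%===========================================================
\section{Frobenius pullbacks on Grassmannians}
\label{Frobenius pullbacks}

Throughout, $k$ is an algebraically closed field of characteristic $p=2$. Let $V$ be
a vector space of dimension $n\geq 4$, and $G$ be the Grassmannian of its
two-dimensional quotients. The tautological quotient $\shE$ has
$\det(\shE)=\O_G(1)$, hence $\shE^\vee=\shE(-1)$. It sits in an exact sequence
\begin{equation}
\label{tautological}
0\lra\shE^\vee\lra V^\vee\otimes\O_G\lra\shQ\lra 0,
\end{equation}
and we have $\Theta_G=\shQ\otimes\shE$ and $\omega_G=\O_G(-n)$. A sheaf is called
\emph{acyclic} if its cohomology vanishes in all degrees, including degree zero.
Write $S^m=\Sym^m(\shE)$. Multiplication of binary forms gives exact sequences
\begin{equation}
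\label{clebsch}
0\lra S^{l-1}\otimes S^{m-1}(1)\lra S^l\otimes S^m\lra S^{l+m}\lra 0
\qquad (l,m\geq 1).
\end{equation}
Bott's Theorem is not available in our characteristic, but the following substitute
suffices.

\begin{lemma}
\label{symmetric powers}
Let $m\geq 0$. The cohomology of $S^m$ is $\Sym^m(V)$, placed in degree zero. The
sheaves $S^m(-j)$ with $1\leq j\leq n-2$ are acyclic. For $n=5$, the cohomology of
$S^m(-4)$ sits in degree three and has dimension $h^0(\O_{\PP^4}(m-3))$.
\end{lemma}

\proof
The flag variety $\PP(\shE)$ has a second projection $q:\PP(\shE)\ra\PP^{n-1}$. This
is a $\PP^{n-2}$-bundle, and the pullback of $\O_G(1)$ has degree one on its fibers.
The tautological sheaf on $\PP(\shE)$ is $\shL=q^*\O(1)$, so $S^m(-j)$ has the same
cohomology as $\shL^{\otimes m}(-j)$. Pushing forward along $q$ gives the first two
assertions. For $n=5$ the dualizing sheaf of $\PP(\shE)$ is $\shL^{\otimes-2}(-4)$,
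so the relative dualizing sheaf for $q$ is $\shL^{\otimes 3}(-4)$. Hence the only
direct image of $\shL^{\otimes m}(-4)$ is $R^3q_*=\O_{\PP^4}(m-3)$.
\qed

\medskip
Let $F:G\ra G$ be the absolute Frobenius, and set
$$
\shM=F^*(\shE)(-1),\quad \shS=S^2(-1)\quadand \shF=F^*(\shE)(1)=\shM(2).
$$
The sheaf $\shM$ has rank two and trivial determinant. Thus $\shM^\vee=\shM$ and
$\shF^\vee=\shM(-2)$, and $\det(\shF)=\O_G(4)$. We identify $F^*(\shE)$ with the
subsheaf of $S^2$ generated by the squares. Because $p=2$, the rule
$xy\mapsto x\wedge y$ is well-defined, and we obtain an exact sequence
\begin{equation}
\label{basic sequence}
0\lra\shM\lra\shS\lra\O_G\lra 0.
\end{equation}
A look at the monomial basis also shows that multiplication gives
\begin{equation}
\label{cubics}
F^*(\shE)\otimes\shE=S^3.
\end{equation}

\begin{proposition}
\label{cohomology M}
For each $n\geq 4$ the following holds:
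\begin{enumerate}
\item The only cohomology of $\shM$ is $h^1=1$, generated by the class $e$ of
\eqref{basic sequence}.
\item The sheaf $\shM(1)=F^*(\shE)$ has no higher cohomology.
\item The only cohomology of $\shE^\vee\otimes\shE$, of $\shM\otimes\shS$ and of
$\shS^\vee\otimes\shS$ is $h^0=1$.
\item The only cohomology of $\shM\otimes\shM$ is $h^0=h^2=1$, and composition with
$e$ is a bijection $\Ext^1(\shM,\O_G)\ra\Ext^2(\shM,\shM)$.
\end{enumerate}
\end{proposition}

\proof
The sheaf $\shS$ is acyclic, which gives (i). Twisting \eqref{basic sequence} by
$\O_G(1)$ and using that $\Sym^2(V)\ra\Lambda^2(V)$ is surjective, we get (ii).

By \eqref{clebsch}, the sheaf $\shE^\vee\otimes\shE$ is an extension of $\shS$ by
$\O_G$, and $\shS\otimes\shS$ has a filtration with subquotients $\O_G$, $S^2(-1)$,
$S^4(-2)$. So both have the cohomology of $\O_G$. Tensoring \eqref{basic sequence}
and then its dual with the acyclic sheaf $\shS$, we see that the same is true for
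$\shM\otimes\shS$ and $\shS^\vee\otimes\shS$. This is (iii). For (iv), apply
$\Hom(\shM,-)$ to \eqref{basic sequence} and use (i) and (iii).
\qed

\medskip
For $n=4$, the class $e$ is Totaro's counterexample to Kodaira Vanishing on the
fivefold $\PP(F^*\shE)$, see \cite{Totaro 2019}. It also prevents $\shM$ from lifting.
A closely related statement on Witt vector bundles is due to De Clercq, Florence and
Lucchini Arteche \cite{De Clercq; Florence; Lucchini Arteche 2018}. We give a direct
argument.

\begin{proposition}
\label{M does not lift}
Let $R$ be a local Artin $W$-algebra with residue field $k$. If $\shM$ lifts to a
locally free sheaf on the Grassmannian $G_R$, then $2=0$ in $R$.
\end{proposition}

\proof
Let $\shM_R$ be a lifting. The kernel of $\shM_R\ra\shM$ is an iterated extension of
copies of $\shM$, and $H^2(G,\shM)=0$. So the class $e$ lifts, and defines an
extension $0\ra\shM_R\ra\shS_R\ra\O_{G_R}\ra 0$. Since $\Ext^1(\shS,\shS)=0$, any two
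liftings of $\shS$ are isomorphic, whence $\shS_R\simeq\Sym^2(\shE_R)(-1)$. We thus
have a surjective symmetric pairing $\shE_R\otimes\shE_R\ra\O_{G_R}(1)$.

From $\End(\shE)=k$ we get $\End(\shE_R)=R$, by induction on the length of $R$. In
other words, every pairing $\shE_R\otimes\shE_R\ra\O_{G_R}(1)$ is a scalar multiple
of the wedge product. Ours is surjective, so the scalar is a unit. The wedge product
is therefore symmetric, and this means $2=0$.
\qed

\begin{proposition}
\label{cohomology five}
Suppose $n=5$. Then the sheaves
$$
\O_G(-j)\ \ (1\leq j\leq 4),\quad \shM(-j)\ \ (1\leq j\leq 3),\quad
\shM\otimes\shM(-1),\quad \Theta_G(-4)
$$
are acyclic. Each sheaf in the following table has exactly one non-zero cohomology
group:
$$
\begin{array}{lcccc}
\toprule
 & \shF & \Theta_G & \Theta_G\otimes\shF^\vee & \shQ\otimes\shF^\vee\\
\midrule
\text{\rm degree}    & 0  & 0  & 2 & 2\\
\text{\rm dimension} & 55 & 24 & 5 & 1\\
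\bottomrule
\end{array}
$$
\end{proposition}

\proof
The claim on $\O_G(-j)$ and $\shM(-j)$ follows from Lemma \ref{symmetric powers} and
\eqref{basic sequence}. The sheaf $\shS\otimes\shS(-1)$ has the acyclic subquotients
$\O_G(-1)$, $S^2(-2)$, $S^4(-3)$. Two applications of \eqref{basic sequence} show that
$\shM\otimes\shS(-1)$ and $\shM\otimes\shM(-1)$ are acyclic. The sheaf
$\shE^\vee\otimes\shE(-4)$ is Serre dual to $\shE^\vee\otimes\shE(-1)$, which has the
acyclic subquotients $\O_G(-1)$ and $S^2(-2)$. As $\shE(-4)$ is acyclic as well,
\eqref{tautological} gives the claim on $\Theta_G(-4)$.

In the sequence $0\ra\shF\ra S^2(1)\ra\O_G(2)\ra 0$, the last two terms have no higher
cohomology by Kempf's Theorem (\cite{Jantzen 2003}, II.4.5), and the Weyl Dimension
Formula gives $h^0=105$ and $h^0=50$, respectively. The map on global sections is
surjective, because its image contains all products of two Pl\"ucker coordinates.
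This settles the first column.

For the other columns we tensor \eqref{tautological} with three sheaves in turn.
Tensoring with $\shE$ shows that the cohomology of $\Theta_G$ is $\End(V)/k$. By
\eqref{cubics} we have $\shE\otimes\shF^\vee=S^3(-3)$, which is acyclic. Hence
$$
H^i(G,\Theta_G\otimes\shF^\vee)=H^{i+1}(G,\shE\otimes S^3(-4))=H^{i+1}(G,S^4(-4)),
$$
where the second equality comes from \eqref{clebsch}. Likewise $\shF^\vee$ is acyclic,
so $H^i(G,\shQ\otimes\shF^\vee)=H^{i+1}(G,S^3(-4))$. Now use Lemma
\ref{symmetric powers}.
\qed

%===========================================================
\section{Zero schemes of dimension four}
\label{Zero schemes}

Until the end of Section \ref{Threefolds} we assume $n=5$, so that $\dim(G)=6$.

\begin{definition}
A global section of $\shF$ is \emph{special} if it lies in the image $\Sigma$ of the
multiplication map $F^*(V)\otimes\Lambda^2(V)\ra H^0(G,\shF)$.
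\end{definition}

In terms of a basis $x_1,\ldots,x_5\in V$, the special sections are the sums
$\sum x_i^2\ell_i$ with $\ell_i\in\Lambda^2(V)$. By Steinberg's Tensor Product Theorem
(\cite{Jantzen 2003}, II.3.17), the representation $F^*(V)\otimes\Lambda^2(V)$ of
$\operatorname{SL}(V)$ is simple. So the multiplication map is injective, and $\Sigma$
has dimension $50$ inside the $55$-dimensional space of all sections.

\begin{lemma}
\label{bertini}
The zero scheme of a general special section is smooth of codimension two. The same
holds for a general section of $\shF$.
\end{lemma}

\proof
The $x_i^2$ generate $F^*(\shE)$, and $\O_G(1)$ is very ample. So for each closed
point $z\in G$ the map $\Sigma\ra\shF/\maxid_z^2\shF$ is surjective. The condition
that $s$ vanishes at $z$ and that its derivative, a $2\times 6$-matrix, has rank at
most one is thus of codimension $2+5>\dim(G)$. This gives the first assertion, and
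the second follows because smoothness is an open condition.
\qed

\medskip
Fix a section $s$, special or not, whose zero scheme $X\subset G$ is smooth of
codimension two. Its normal sheaf is $\shN=\shF|X$, and we have the Koszul resolution
$$
0\lra\O_G(-4)\lra\shF^\vee\lra\O_G\lra\O_X\lra 0.
$$
For each locally free sheaf $\shG$ such that $\shG(-4)$ is acyclic, it yields a long
exact sequence
\begin{equation}
\label{restriction}
H^i(G,\shG\otimes\shF^\vee)\ra H^i(G,\shG)\ra H^i(X,\shG|X)
\ra H^{i+1}(G,\shG\otimes\shF^\vee),
\end{equation}
which is natural in $\shG$.

\begin{proposition}
\label{fano invariants}
The scheme $X$ is a Fano fourfold with $\omega_X=\O_X(-1)$ and $K_X^4=23$. The sheaves
$\O_X$ and $\O_X(1)$ have no higher cohomology, and $h^0(\O_X(1))=10$. The $\ell$-adic
Betti numbers satisfy $b_1=b_3=0$ and $b_2=1$. In particular, the Picard number is one.
\end{proposition}

\proof
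By \eqref{restriction} and Proposition \ref{cohomology five}, the sheaves $\O_X$ and
$\O_X(1)$ have the same cohomology as $\O_G$ and $\O_G(1)$. In particular $X$ is
non-empty and connected. The Adjunction Formula gives $\omega_X=\O_X(-5+4)$.

Set $h=c_1(\shE)$ and $\sigma=c_2(\shE)$. On $G$ we have $h^6=5$, $h^4\sigma=2$ and
$h^2\sigma^2=\sigma^3=1$. Frobenius doubles the Chern roots, so the class of $X$ is
$c_2(\shF)=3h^2+4\sigma$. On $X$ this gives
\begin{equation}
\label{numbers}
h^4=23,\quad h^2\sigma=10\quadand \sigma^2=7.
\end{equation}
The tautological sheaf on $\PP(\shF)$ is very ample, and $s$ defines a section of it.
The complement of the resulting divisor is affine of dimension seven, and is a bundle
of affine lines over $U=G\smallsetminus X$. Artin Vanishing gives
$H^i(U,\QQ_\ell)=0$ for $i>7$, hence $H^i_c(U,\QQ_\ell)=0$ for $i<5$ by Poincar\'e
Duality. Thus $X$ and $G$ have the same Betti numbers in degrees $i\leq 3$.
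\qed

\begin{proposition}
\label{embedded obstruction}
Let $R$ be a local Artin $W$-algebra with residue field $k$. If $X\subset G$ lifts to
an $R$-flat closed subscheme $X_R\subset G_R$, then $2=0$ in $R$.
\end{proposition}

\proof
We use Serre's construction. Let $\shI$ and $\shI_R$ be the ideal sheaves of $X$ and
$X_R$. The determinant of the normal sheaf of $X_R$ lifts $\O_X(4)$, so it is
isomorphic to $\O_{X_R}(4)$, because $H^1(X,\O_X)=0$. Therefore
$$
\underline{\Hom}(\shI_R(4),\O_{G_R})=\O_{G_R}(-4)\quadand
\underline{\Ext}^1(\shI_R(4),\O_{G_R})\simeq\O_{X_R}.
$$
The first sheaf is acyclic, so $\Ext^1(\shI_R(4),\O_{G_R})\simeq H^0(X_R,\O_{X_R})$.
The unit section defines an extension $0\ra\O_{G_R}\ra\shF_R\ra\shI_R(4)\ra 0$ whose
middle term is locally free. Its restriction to $G$ is a non-split extension of
$\shI(4)$ by $\O_G$. The same computation gives $\Ext^1(\shI(4),\O_G)=k$, so the middle
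term of this restriction is $\shF$. Now apply Proposition \ref{M does not lift} to
$\shF_R(-2)$.
\qed

\medskip
We now turn to abstract deformations. Consider the vector spaces
$$
T=H^2(G,\Theta_G\otimes\shF^\vee)\quadand L=H^2(G,\shF\otimes\shF^\vee),
$$
which do not depend on $s$. They have dimensions five and one, the latter because
$\shF\otimes\shF^\vee=\shM\otimes\shM$. The sequence \eqref{restriction} gives
\begin{align*}
H^0(X,\Theta_G|X)&=H^0(G,\Theta_G), & H^1(X,\Theta_G|X)&=T,\\
H^0(X,\shN)&=H^0(G,\shF)/ks,        & H^1(X,\shN)&=L,
\end{align*}
and shows that these two sheaves have no further cohomology. So
$0\ra\Theta_X\ra\Theta_G|X\ra\shN\ra 0$ induces an exact sequence
\begin{equation}
\label{tangent sequence}
H^0(G,\shF)\stackrel{\rho}{\lra} H^1(X,\Theta_X)\lra T\stackrel{\delta_s}{\lra} L
\lra H^2(X,\Theta_X)\lra 0,
\end{equation}
where $\rho$ is the Kodaira--Spencer map. Moreover $H^i(X,\Theta_X)=0$ for $i\geq 3$, and
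\begin{equation}
\label{euler tangent}
\chi(\Theta_X)=(24-5)-(54-1)=-34.
\end{equation}

%===========================================================
\section{The obstruction pairing}
\label{Pairing}

Everything now depends on the map $\delta_s:T\ra L$. We first describe it in a way
that makes sense for arbitrary sections $s$.

Let $\shA$ be the sheaf of differential operators of order at most one on $\O_G(1)$,
regarded as a left $\O_G$-module. It is an extension
$$
0\lra\O_G\lra\shA\lra\Theta_G\lra 0.
$$
Such operators commute with multiplication by squares. Hence they act on $\shF$, by
the formula $D(x^2\ell)=x^2D(\ell)$. Each global section $s$ of $\shF$ thus defines an
$\O_G$-linear map
$$
d_s:\shA\lra\shF,\quad D\longmapsto D(s).
$$
On the subsheaf $\O_G$ this is multiplication by $s$. If the zero scheme $X$ is smooth
of codimension two, $d_s$ induces the canonical surjection $\Theta_G|X\ra\shN$.

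Since $\shF^\vee$ is acyclic, we have $T=H^2(G,\shA\otimes\shF^\vee)$. The sheaf
$\shA(-4)$ is acyclic as well, and the naturality of \eqref{restriction} shows that
$\delta_s$ is the map
$$
H^2(G,\shA\otimes\shF^\vee)\lra H^2(G,\shF\otimes\shF^\vee)
$$
induced by $d_s$. We take this as the definition of $\delta_s$ for all $s$. It is
clearly linear in $s$.

\begin{theorem}
\label{pairing}
The map $H^0(G,\shF)\ra\Hom(T,L)$, $s\mapsto\delta_s$ is surjective, and its kernel
consists of the special sections.
\end{theorem}

The proof reduces to a computation on the four-dimensional Grassmannian, which we
carry out first. Let $Z$ be the Grassmannian attached to a vector space $V'$ of
dimension four, with its sheaves $\shE_Z,\shM_Z,\shF_Z$. The kernel $\shR$ of
$V'\otimes\O_Z\ra\shE_Z$ has rank two. Pulling back by Frobenius and twisting gives an
exact sequence
\begin{equation}
\label{kappa}
0\lra\shK\lra\O_Z(1)^{\oplus 4}\lra\shF_Z\lra 0,
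\end{equation}
with $\shK=F^*(\shR)(1)=F^*(\shR^\vee)(-1)$. We may also view $Z$ as the Grassmannian
for the dual of $V'$, with tautological quotient $\shR^\vee$. Then $\shK$ plays the role
of $\shM$, so Proposition \ref{cohomology M} applies to it.

\begin{lemma}
\label{product nonzero}
The only cohomology of $\shF_Z^\vee$ is $h^2=1$. For each non-zero
$\eta\in\Ext^2(\shF_Z,\O_Z)$ there is a section $s:\O_Z\ra\shF_Z$ such that
$s\circ\eta\in\Ext^2(\shF_Z,\shF_Z)$ is non-zero.
\end{lemma}

\proof
Let $\kappa\in\Ext^1(\shF_Z,\shK)$ be the class of \eqref{kappa}. As $\O_Z(-1)$ is
acyclic, composition with $\kappa$ gives bijections
$\Ext^{i-1}(\shK,\O_Z)\ra\Ext^i(\shF_Z,\O_Z)$. This proves the first claim, and allows
us to write $\eta=e'\circ\kappa$ with a non-zero $e'\in\Ext^1(\shK,\O_Z)$.

Since $H^1(Z,\O_Z(1))=0$, there is a section $s$ for which $\kappa\circ s$ generates
$H^1(Z,\shK)$. Put $g=s\circ e'\in\Ext^1(\shK,\shF_Z)$. Then
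$\kappa\circ g=(\kappa\circ s)\circ e'$ is non-zero by Proposition
\ref{cohomology M} (iv), so $g\neq 0$. By part (ii) of that proposition,
$\Ext^1(\O_Z(1),\shF_Z)$ vanishes. Hence the connecting map
$\Ext^1(\shK,\shF_Z)\ra\Ext^2(\shF_Z,\shF_Z)$ is injective, and
$s\circ\eta=g\circ\kappa\neq 0$.
\qed

\medskip
\emph{Proof of Theorem \ref{pairing}.}
If $s=\sum x_i^2\ell_i$ is special, $d_s$ factors over the map
$\shA\ra\O_G(1)^{\oplus 5}$ given by $D\mapsto(D\ell_1,\ldots,D\ell_5)$. The sheaf
$\O_G(1)\otimes\shF^\vee=\shM(-1)$ is acyclic, so $\delta_s=0$.

We shall construct a linear map $V\ra T$, $x\mapsto t_x$ such that for each $x\neq 0$
there is some $s$ with $\delta_s(t_x)\neq 0$. This map is then injective, hence
bijective. So no non-zero vector of $T$ is killed by all $\delta_s$, which gives the
surjectivity. The kernel then has dimension $50$, and must coincide with $\Sigma$.

Fix $x\in V$. The Lie algebra $\End(V)$ acts on $\O_G(1)$ by operators of order at most
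one. For $v\in V^\vee$, let $D_v$ be the operator attached to the endomorphism
$y\mapsto v(y)x$. On global sections it is given by
\begin{equation}
\label{operator}
D_v(y\wedge z)=v(y)\,x\wedge z+v(z)\,y\wedge x.
\end{equation}
Extend $v\mapsto D_v$ to an $\O_G$-linear map $V^\vee\otimes\O_G\ra\shA$. Since $\O_G(1)$
is very ample, the evaluation map $\shA\ra\Lambda^2(V)^\vee\otimes\O_G(1)$ is injective on
each fiber. So identities between local sections of $\shA$, or of its restriction to a
closed subscheme, can be tested on the $y\wedge z$.

If $v$ is a local section of the subsheaf $\shE^\vee$, then $y\mapsto v(y)x$ is an
endomorphism of $\shE$ with trace $v(x)$. So the right side of \eqref{operator} equals
$v(x)\,y\wedge z$. In turn, the map $v\mapsto v(x)-D_v$ vanishes on $\shE^\vee$, and induces
$$
\lambda_x:\shQ\lra\shA.
$$
Choose a generator $\eta$ of the one-dimensional space $H^2(G,\shQ\otimes\shF^\vee)$, and
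define $t_x=\lambda_x(\eta)\in T$. This is linear in $x$.

Now suppose $x\neq 0$. Its zero scheme $Z\subset G$, as a section of $\shE$, is the
Grassmannian for $V'=V/kx$. The composite map $V'^\vee\otimes\O_G\ra\shQ$ has the same
kernel and cokernel as $x:\shE^\vee\ra\O_G$. This gives an exact sequence
$$
0\lra\O_G(-1)\lra V'^\vee\otimes\O_G\lra\shQ\stackrel{\pi}{\lra}\O_Z\lra 0,
$$
with $\pi(v)=v(x)$. After tensoring with $\shF^\vee$ the first two terms are acyclic, so
$\pi(\eta)\in H^2(Z,\shF_Z^\vee)$ is non-zero. By \eqref{operator}, all $D_v$ vanish in
$\shA|Z$. Thus $\lambda_x|Z$ is the map $\pi$, followed by the inclusion
$\O_Z\subset\shA|Z$. Consequently
$$
\delta_s(t_x)|Z=(s|Z)\circ\pi(\eta)\in\Ext^2(\shF_Z,\shF_Z).
$$
In view of Lemma \ref{product nonzero}, it only remains to see that every section of
$\shF_Z$ extends to $G$. By the Koszul complex for $Z$, this follows from the vanishing of
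$H^1(G,\shF\otimes\shE^\vee)=H^1(G,S^3)$ and of $H^2(G,\shF(-1))=H^2(G,F^*\shE)$.
\qed

\medskip
The maps $d_s$ also control the global vector fields:

\begin{proposition}
\label{vector fields}
For a general special section, and also for a general section, the zero scheme $X$ has
$h^0(\Theta_X)=0$.
\end{proposition}

\proof
The group $H^0(X,\Theta_X)$ is the kernel of the map $H^0(G,\shA)/k\ra H^0(G,\shF)/ks$
induced by $d_s$, and $d_s(1)=s$. So it vanishes if $d_s$ is injective on global sections.
This is an open condition on $s$, and we verify it for $s=\sum x_i^2\ell_i$ with
$\ell_i=x_i\wedge x_{i+1}$, indices taken modulo five.

Each global operator has the form $D=\xi+c$ with $\xi\in\End(V)$ and $c\in k$. Suppose
$D(s)=0$. As the multiplication map is injective, we get $\xi(\ell_i)=c\ell_i$ for all $i$.
Then $\xi$ stabilizes each plane $kx_i+kx_{i+1}$, so it is diagonal, and its entries
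satisfy $\xi_i+\xi_{i+1}=c$. Thus $\xi_i=\xi_{i+2}$ for all $i$, and $\xi$ is a scalar. So $D$
is a constant that kills $s$, whence $D=0$.
\qed

%===========================================================
\section{The miniversal deformation}
\label{Miniversal}

Let $X\subset G$ be the zero scheme of a section $s$ of $\shF$, smooth of dimension four.
Write $A$ for the complete local $W$-algebra that gives the base of its miniversal formal
deformation. We use the following standard fact (\cite{Schroeer 2021}, Lemma 3.1): $A$ is
the quotient of a power series ring over $W$ in $h^1(\Theta_X)$ variables by
$h^2(\Theta_X)$ equations, which modulo $2$ have neither constant nor linear terms. We can
now prove our main result.

\begin{theorem}
\label{miniversal}
If $s$ is not special, then $H^2(X,\Theta_X)=0$, and $A$ is a power series ring over $W$ in
$34+h^0(\Theta_X)$ variables. If $s$ is special, then $h^2(\Theta_X)=1$, the scheme $X$ does
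not lift to $W_2$, and
$$
A\simeq W[[a_1,\ldots,a_5,b_1,\ldots,b_5,t_1,\ldots,t_r]]/(a_1b_1+\ldots+a_5b_5-2),
$$
with $r=25+h^0(\Theta_X)$.
\end{theorem}

\proof
If $s$ is not special, $\delta_s$ is non-zero by Theorem \ref{pairing}, hence surjective.
The assertion then follows from \eqref{tangent sequence} and \eqref{euler tangent}.

Suppose from now on that $s$ is special, so $\delta_s=0$. Then $H^1(X,\Theta_X)\ra T$ is
surjective, and the connecting map $H^1(X,\shN)\ra H^2(X,\Theta_X)$ is bijective. In
particular $h^2(\Theta_X)=1$, and $d=h^1(\Theta_X)$ equals $35+h^0(\Theta_X)$.

We first check that $X$ does not lift to $W_2$. Choose liftings inside $G_{W_2}$ for the
members of an affine open covering of $X$. On overlaps they differ by a cocycle with values
in $\shN$, whose class is the obstruction to lifting the subscheme $X\subset G$. By
Proposition \ref{embedded obstruction} this class is non-zero. Lifting the cocycle to a
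cochain with values in $\Theta_G|X$ gives isomorphisms between the local liftings, and their
failure to satisfy the cocycle condition is the coboundary of this cochain. So the connecting
map sends our class to the obstruction to lifting the abstract scheme $X$, which is therefore
non-zero.

Next we bring the equation into a preliminary form. Write $A=P/(f)$, where $P$ is a power
series ring over $W$ in $d$ variables, with maximal ideal $\maxid$. The image of the
Kodaira--Spencer map $\rho$ has dimension $m=d-5$. Choose sections $s_1,\ldots,s_m$ of $\shF$
that map to a basis of this image. The zero scheme of $s+\sum y_js_j$ is a deformation of $X$
over $k[[y_1,\ldots,y_m]]$. It is induced by a homomorphism $A\ra k[[y_1,\ldots,y_m]]$, which
is surjective because the $\rho(s_j)$ are linearly independent. So we may choose the variables
in such a way that
$$
P=W[[a_1,\ldots,a_5,y_1,\ldots,y_m]]\quadand f=2u+\sum_{i=1}^5a_ig_i
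$$
for certain $u,g_i\in P$. We have $g_i\in\maxid$, as $f$ has no linear terms modulo $2$.
Moreover $u$ is a unit, for otherwise sending all variables to zero would define a
homomorphism $A\ra W_2$.

It remains to show that $g_1,\ldots,g_5$ are linearly independent in the vector space
$\maxid/(\maxid^2,2,a_1,\ldots,a_5)$. Indeed, the $a_i$ and $b_i=-g_i/u$ then belong to a
system of variables for $P$, and $-f/u=\sum a_ib_i-2$.

For $s'\in H^0(G,\shF)$, let $X'$ be the zero scheme of $s+\epsilon s'$ over the ring of dual
numbers $k[\epsilon]$. It is induced by a unique homomorphism $\varphi:A\ra k[\epsilon]$, which
depends only on $\rho(s')$, and hence satisfies $\varphi(a_i)=0$. Writing
$\varphi(g_i)=\epsilon\gamma_i(s')$ defines a linear map
$$
\gamma=(\gamma_1,\ldots,\gamma_5):H^0(G,\shF)\lra k^5,
$$
and our task is to prove that it is surjective. By Theorem \ref{pairing}, it suffices to show
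that $\gamma(s')=0$ implies $\delta_{s'}=0$.

So assume $\varphi(g_i)=0$ for all $i$. Let $\tau\in H^1(X,\Theta_X)$ be arbitrary,
corresponding to a homomorphism $\varphi_\tau:A\ra k[\epsilon']$ into another copy of the dual
numbers. Define
$$
\psi:P\lra k[\epsilon,\epsilon']/(\epsilon^2,\epsilon'^2)
$$
by sending each variable to the sum of its images under $\varphi$ and $\varphi_\tau$. Both
$\psi(a_i)$ and $\psi(g_i)$ are multiples of $\epsilon'$, so $\psi(f)=0$. We thus obtain a
deformation of $X$ that restricts to $X'$ for $\epsilon'=0$, and to the deformation $\tau$ for
$\epsilon=0$. In other words, $\tau$ lifts to $H^1(X',\Theta_{X'/k[\epsilon]})$.

The terms in the Koszul complex for $X'$ are base-changes from $k$, so the computation that led
to \eqref{tangent sequence} carries over to $k[\epsilon]$. It gives an exact sequence
$$
H^1(X',\Theta_{X'/k[\epsilon]})\lra T\otimes k[\epsilon]\lra L\otimes k[\epsilon],
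$$
where the second map is $\delta_s+\epsilon\delta_{s'}=\epsilon\delta_{s'}$. We just saw that the
first map is surjective modulo $\epsilon$. It follows that $\delta_{s'}=0$.
\qed

\begin{corollary}
\label{consequences}
The ring $A$ is regular and $W$-flat, and $X$ lifts to a smooth projective scheme over
$W[\sqrt{2}]$. The following conditions are equivalent:
\begin{enumerate}
\item The section $s$ is special.
\item There is no lifting of $X$ to $W_2$.
\item The ring $A/2A$ is singular.
\item The group $H^2(X,\Omega^3_X\otimes\omega_X^{\otimes-1})$ is non-zero.
\end{enumerate}
If they do not hold, $X$ lifts to a smooth projective scheme over $W$.
\end{corollary}

\proof
We have $\Theta_X=\Omega^3_X\otimes\omega_X^{\otimes-1}$, so the statements on $A$ and the
equivalences can be read off from the theorem. For special $s$, set $a_1=b_1=\sqrt{2}$ and send
the other variables to zero. The anticanonical sheaf is ample and extends to every deformation,
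so all formal liftings are algebraizable, by Grothendieck's Existence Theorem.
\qed

\medskip
Note that condition (iv) is a failure of Akizuki--Nakano Vanishing. By Lemma \ref{bertini},
both cases of the theorem occur.

%===========================================================
\section{Fano fourfolds over the complex numbers}
\label{Complex}

We now examine the generic fibers of these liftings.

\begin{theorem}
\label{complex fano}
There is a smooth complex Fano fourfold whose anticanonical class is very ample and generates
the Picard group, with $K^4=23$ and $h^0(-K)=10$. Its tangent sheaf has $h^0(\Theta)=0$ and
$h^1(\Theta)=34$, and its Hodge numbers are
$$
h^{1,1}=1,\quad h^{1,2}=0,\quad h^{1,3}=5\quadand h^{2,2}=52.
$$
\end{theorem}

\proof
Take $k=\bar{\FF}_2$, and let $X$ be the zero scheme of a general section of $\shF$. By
Corollary \ref{consequences} it lifts to a smooth projective $W$-scheme. Choose an embedding
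$W\subset\CC$, and let $X_\CC$ be the resulting complex manifold.

The anticanonical sheaf of $X$ is very ample and has no higher cohomology. So its ten sections
lift, and embed $X_\CC$ into $\PP^9$. Betti numbers and Chern numbers are constant in smooth
proper families. The Picard group of a complex Fano manifold is free of rank $b_2$, here of rank
one. The canonical class is a generator, because $K^4=23$ is not divisible by a non-trivial
fourth power.

Proposition \ref{vector fields} and Theorem \ref{miniversal} show that the cohomology of
$\Theta_X$ sits in degree one and has dimension $34$. By semicontinuity, the same holds on
$X_\CC$.

For the Hodge numbers we compute Chern classes on $X$. From \eqref{tautological} we get
$$
c(\Theta_X)=\frac{(1+h+\sigma)^5}{(1-h^2+4\sigma)(1+4h+3h^2+4\sigma)},
$$
which expands to
$$
c_1=h,\quad c_2=4h^2-3\sigma,\quad c_3=8h\sigma-4h^3,\quad c_4=20h^4-52h^2\sigma+18\sigma^2.
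$$
With \eqref{numbers} we find $c_1^2c_2=62$, $c_1c_3=-12$ and $c_4=66$. Hence $b_4=62$, and
Hirzebruch--Riemann--Roch gives
$$
\chi(\Omega^1)=4\chi(\O)-\frac{2c_4+c_1c_3}{12}=-6.
$$
On $X_\CC$ we have $h^{0,i}=0$ for $i>0$, and also $h^{1,1}=1$ and $h^{1,2}=0$, by Proposition
\ref{fano invariants}. It follows that $h^{1,3}=5$ and $h^{2,2}=62-10=52$.
\qed

\medskip
The smooth hyperplane sections of $X_\CC$ are Calabi--Yau threefolds in $\PP^8$ of Picard number
one. By the above they have $h^3=23$, $c_2h=62$ and Euler number $-12-62=-74$.

Our argument does not provide equations for $X_\CC$. Natural candidates are the linear sections
of codimension five of the variety in $\PP^{14}$ given by $Mx=0$ and
$\operatorname{adj}(M)=txx^T$, where $M$ is a symmetric $4\times 4$-matrix, $x$ is a column
vector and $t$ is a scalar. I have not proved that these belong to the same family.

%===========================================================
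\section{Calabi--Yau threefolds}
\label{Threefolds}

We return to characteristic two. By a \emph{Calabi--Yau threefold} we mean a smooth connected
projective threefold $Y$ with $\omega_Y=\O_Y$ and $h^1(\O_Y)=h^2(\O_Y)=0$.

\begin{theorem}
\label{calabi-yau}
Let $X$ be a smooth fourfold defined by a special section $s$, and $Y\subset X$ be a smooth
hyperplane section. Then $Y$ is a Calabi--Yau threefold of Picard number one. It lifts to
$W[\sqrt{2}]$ but not to $W_2$, and the base of its miniversal deformation over $k$ is singular.
\end{theorem}

\proof
Proposition \ref{fano invariants}, together with Serre Duality and Weak Lefschetz, shows that $Y$
is a Calabi--Yau threefold with $b_2=1$ and $H^1(Y,\O_Y(1))=0$. Anticanonical sections extend to
any lifting of $X$, so $Y$ lifts to $W[\sqrt{2}]$.

The normal sheaf of $Y\subset G$ is the sum of $\shF|Y$ and $\O_Y(1)$, so its first cohomology is
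$H^1(Y,\shF|Y)$. We need two facts:
\begin{enumerate}
\item The restriction map $L=H^1(X,\shF|X)\ra H^1(Y,\shF|Y)$ is injective.
\item The canonical map $H^1(Y,\Theta_G|Y)\ra H^1(Y,\shF|Y)$ is zero.
\end{enumerate}
For (i), apply \eqref{restriction} to $\shG=\shF(-1)=\shM(1)$. The sheaves $\shM(-3)$ and
$\shM\otimes\shM(-1)$ are acyclic, so $H^1(X,\shF(-1)|X)=H^1(G,\shM(1))=0$. For (ii), note that
$H^1(Y,\shA|Y)\ra H^1(Y,\Theta_G|Y)$ is surjective, because $h^2(\O_Y)=0$. The map $d_s$ factors
over $\O_G(1)^{\oplus 5}$, and $H^1(Y,\O_Y(1))$ vanishes.

Intersecting local liftings of $X$ in $G_{W_2}$ with a fixed lifting of the hyperplane, we see
that the obstruction to lifting $Y\subset G$ is the restriction of the one for $X\subset G$. By
(i) it is non-zero, and by (ii) its image in $H^2(Y,\Theta_Y)$ remains non-zero. As in the proof
of Theorem \ref{miniversal}, we conclude that $Y$ does not lift to $W_2$.

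Finally, choose a section $s'$ and some $t\in T$ with $\delta_{s'}(t)\neq 0$. Let $Y'\subset X'$
be the deformations over $k[\epsilon]$ defined by $s+\epsilon s'$ and the given hyperplane. By
(ii), the restriction $t|Y$ comes from some $\tau\in H^1(Y,\Theta_Y)$. Suppose that the base of
the miniversal deformation over $k$ is regular. Then $Y'$ and $\tau$ extend to a common
deformation over $k[\epsilon,\epsilon']/(\epsilon^2,\epsilon'^2)$, so $\tau$ lifts to
$H^1(Y',\Theta_{Y'/k[\epsilon]})$. The image of this lift in $H^1(Y',\Theta_G|Y')$ has the form
$t|Y'+\epsilon t_1$ with $t_1\in H^1(Y,\Theta_G|Y)$, and maps to zero in $H^1(Y',\shF|Y')$. The
second summand maps to zero by (ii). The first maps to the restriction of
$$
\epsilon\delta_{s'}(t)\in L\otimes k[\epsilon]=H^1(X',\shF|X').
$$
This restriction is non-zero, because the vanishing of $H^1(X,\shF(-1)|X)$ implies that of
$H^1(X',\shF(-1)|X')$. We have reached a contradiction.
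\qed

%===========================================================
\section{Supersingular Enriques surfaces}
\label{Enriques}

In this last section we explain how Enriques surfaces enter the picture. Let $Z$ be the
Grassmannian for a vector space $V'$ of dimension four, which is a smooth quadric in $\PP^5$.
Choose a basis $x_1,\ldots,x_4\in V'$ and general linear forms
$\ell_1,\ldots,\ell_4\in\Lambda^2(V')$. Let $S\subset Z$ be the zero scheme of the section
$s=\sum x_i^2\ell_i$ of $\shF_Z$. Such surfaces arise by intersecting our special fourfolds with
the subschemes $Z\subset G$ from Section \ref{Pairing}.

\begin{proposition}
\label{supersingular}
The scheme $S$ is a supersingular Enriques surface.
\end{proposition}

\proof
As in Lemma \ref{bertini}, $S$ is smooth of dimension two, the relevant codimension now being
$2+3>4$. The Adjunction Formula gives $\omega_S=\O_S$. The Koszul complex and Lemma
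\ref{product nonzero} yield $h^0(\O_S)=h^1(\O_S)=1$, hence $\chi(\O_S)=1$. By the classification
\cite{Bombieri; Mumford 1976}, $S$ is an Enriques surface that is either ordinary or
supersingular. In the ordinary case there are no non-zero global vector fields (see
\cite{Schroeer 2021}, Proposition 7.1). Since $\Theta_S\simeq\Omega^1_S$, it suffices to find a
non-zero global one-form.

The section $\ell=(\ell_1,\ldots,\ell_4)$ of $\O_Z(1)^{\oplus 4}$ maps to $s$ in the sequence
\eqref{kappa}, so on $S$ it is a section of $\shK|S$. Differential operators $D$ of order at most
one on $\O_S(1)$ commute with the surjection in \eqref{kappa}, and thus preserve $\shK|S$. The map
$$
D\longmapsto\ell\wedge D(\ell)\in\det(\shK|S)=\O_S
$$
is $\O_S$-linear and kills the operators of order zero. It therefore defines a global one-form.

The four hyperplanes $\ell_i=0$ meet $Z$ transversally in two points. Let $z$ be one of them; it
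lies on $S$. In a local basis of $\shK|S$, the two coordinates $u,v$ of $\ell$ generate the
maximal ideal of $\O_{S,z}$. Our form is congruent to $u\,dv-v\,du$ modulo $\maxid_z^2$, hence is
non-zero.
\qed

\medskip
Ran and Rathmann \cite{Ran; Rathmann 2025} obtained non-classical Enriques surfaces in a similar
way, from a sheaf of rank two on $\PP^2\times\PP^2$. Over the complex numbers, Kuznetsov
\cite{Kuznetsov 2019} observed that blowing up $Z$ along a Reye congruence gives a Fano fourfold.
Here is the counterpart for our surfaces:

\begin{theorem}
\label{blowing-up}
The blowing-up $\tilde{Z}$ of $Z$ with center $S$ is a smooth Fano fourfold whose Hodge--de Rham
spectral sequence does not degenerate on the $E_1$-page.
\end{theorem}

\proof
Let $\shI$ be the ideal sheaf of $S$, and $E\subset\tilde{Z}$ be the exceptional divisor. The
surjection $\shF_Z\ra\shI(4)$ from the Koszul complex defines a closed embedding
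$\tilde{Z}\subset\PP(\shF_Z)$. The tautological sheaf restricts to
$\O_{\tilde{Z}}(-E)\otimes\O_Z(4)$, which is the anticanonical sheaf. It is very ample, because
$\shF_Z$ is a quotient of $\O_Z(1)^{\oplus 4}$.

Both the Hodge cohomology and the de Rham cohomology of $\tilde{Z}$ are the direct sum of the
respective cohomology of $Z$ and a shifted copy of that of $S$, see
\cite{Achinger; Zdanowicz 2017}. For a supersingular Enriques surface the spectral sequence does
not degenerate on the $E_1$-page (\cite{Illusie 1979}, II, Proposition 7.3.8). So the total
dimension of Hodge cohomology exceeds that of de Rham cohomology for $S$, and hence also for
$\tilde{Z}$.
\qed

%===========================================================
\end{document}
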